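\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\sA}{\mathsf A}
\newcommand{\sD}{\mathsf D}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

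\begin{document}

\title[KPZ from a Hamiltonian chain]{Derivation of the KPZ equation from a Hamiltonian chain of oscillators with random masses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KPZ equation, stochastic Burgers equation, Fermi-Pasta-Ulam-Tsingou chain, random masses, nonlinear fluctuating hydrodynamics}

\begin{abstract}
Nonlinear fluctuating hydrodynamics predicts that sound waves in a one-dimensional Hamiltonian system in thermal equilibrium obey the Kardar-Parisi-Zhang (KPZ) equation. The existing derivations for chains of oscillators put noise into the microscopic dynamics. We consider the Fermi-Pasta-Ulam-Tsingou chain with weakly random masses, started from its Gibbs measure and evolved by Newton's equations alone. We prove that in a low temperature regime, for almost every choice of the masses, the fluctuation field of the sound mode converges to the stationary stochastic Burgers equation, which governs the slope of the KPZ equation. A Taylor expansion extracts the harmonic chain as the main part and gives the nonlinear term. The viscosity comes from backscattering. The martingale property of the noise comes from the fact that no signal travels appreciably faster than sound.
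\end{abstract}

\maketitle

\section{Introduction}
The slope $u=\partial_xh$ of a solution of the Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ} satisfies the stochastic Burgers equation (SBE)
\begin{equation}\label{eq:intro}
\partial_tu=\nu\partial_x^2u-\gamma\partial_x(u^2)+\sqrt D\,\partial_x\dot W,\qquad (t,x)\in[0,\infty)\times\R,
\end{equation}
where $\dot W$ is space-time white noise. The stationary solution is a white noise in space at each time, so its square has to be constructed by a limiting procedure. Since \cite{BG}, the equation has been obtained from many Markov processes. In equilibrium, the theory of energy solutions \cite{GJ,GuJ,GP} gives a general way to do this.

The same equation is expected in deterministic mechanics. According to van Beijeren \cite{vB} and Spohn \cite{Sp}, each sound mode of a generic anharmonic chain is described by \eqref{eq:intro} in a frame moving with the speed of sound. In their theory the viscosity and the noise are postulated, and the problem is to obtain them from Newton's equations. (See \cite{LLP} for a recent review.) For chains perturbed by a conservative noise, the SBE is derived in \cite{ABGS,GH,HO}. There the added noise supplies both the limiting martingale and the Dirichlet form on which all dynamical estimates rest. For chains without noise, the known results are of a different nature. They include Korteweg-de Vries limits \cite{KL,HJ}, adiabatic invariants in the thermodynamic limit \cite{GMMP,BCM}, kinetic equations \cite{VW}, fluctuations of the Toda lattice \cite{AN}, and Euler equations for the disordered harmonic chain \cite{BHO}. For hard spheres, a linear stochastic equation is derived in \cite{BGSS}. To our knowledge, \eqref{eq:intro} has not been derived for any chain that evolves by Newton's equations alone.

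In this paper we give such a derivation for the Fermi-Pasta-Ulam-Tsingou (FPUT) chain with independent random masses of small variance. The masses do not change in time, and the result holds for almost every choice of them. Once they are fixed, the only randomness is in the initial condition. The variance of the masses is tuned with the temperature, within a polynomial range. We do not treat equal masses, or disorder of fixed strength.

Our starting point is the idea of Hayashi \cite{H}, who derived coupled KPZ equations from strongly asymmetric diffusions by rescaling the potential:
\[
V_\beta(r)=\beta^{-2}V(\beta r)=\tfrac12r^2+\tfrac{\alpha\beta}3r^3+O(\beta^2).
\]
The harmonic part is the main part, and $\beta$ is chosen so that the cubic part survives as the Burgers nonlinearity. The other terms are removed by integration by parts, or because they lie in the range of the generator. For a Hamiltonian chain $\beta^2$ is the temperature, and the generator has no symmetric part. Three facts take its place.

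First, a pulse in the harmonic chain with random masses spreads according to a heat equation and sheds a small reflected wave. This is the O'Doherty-Anstey effect \cite{OA,FGPS}, and it gives the viscosity. Weakly nonlinear pulses in random media at rest are studied in \cite{FGN}, where a viscous Burgers equation appears, and in \cite{MW}. These works are at zero temperature, so they involve neither thermal noise nor a singular product.

Second, the speed of sound is essentially the maximal speed of propagation, even for the nonlinear dynamics. Hence the past of an observer moving with the sound is a function of the present configuration near and behind the observer. The waves that will be reflected into the observer's window are still ahead. Since the Gibbs measure is a product measure, they are independent of the past, and this gives the martingale. Propagation bounds for anharmonic chains go back to \cite{MPPT}. The exponential weights by which we reach the exact speed come from the stability theory of solitary waves \cite{PW,FP}. A related Markov structure along light rays is known for quantum circuits \cite{BKP}.

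Third, short waves are slower than sound, so the same weights damp the response of the chain to an external force. An exact identity of Jarzynski type \cite{J} converts this pathwise bound into a bound on the variance of time integrals. It replaces the Kipnis-Varadhan inequality in the proof of the second-order Boltzmann-Gibbs principle.

\subsection*{Organization of the Paper}
Section \ref{sec:model} describes the model and the result, and states three dynamical estimates. Assuming these, we prove the second-order Boltzmann-Gibbs principle in Section \ref{sec:BG}, prove tightness in Section \ref{sec:tight}, and identify the limit in Section \ref{sec:id}. The three estimates are proved in Sections \ref{sec:resp} and \ref{sec:noise}.

\subsection*{Notations}
We write $\nabla^+f_j=f_{j+1}-f_j$, $\nabla^-f_j=f_j-f_{j-1}$ and $\Delta=\nabla^-\nabla^+$. The inner product of $L^2(\R)$ is $(f,g)$, and $\|Y\|_p$ is the $L^p$ norm of a random variable. The scaling parameter $n$ is large, and $\epsilon>0$ is a small numerical constant. Constants $C$ may depend on the potential, the law of the masses, $\epsilon$, $p$, the time horizon $T$ and fixed test functions.

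We write $Y=O_*(B)$ if $\|Y\|_p\le Cn^{c\epsilon}B$ for all $p<\infty$, where $c$ is a numerical constant independent of $\epsilon$ and $p$. The notation also applies to deterministic quantities. Only finitely many constants $c$ occur, and $\epsilon$ is chosen last. A quantity is \emph{negligible} if $\|Y\|_p=O(n^{-q})$ for all $p,q$. An event holds \emph{with overwhelming probability} if the indicator of its complement is negligible. All such bounds are uniform in times, sites and the other parameters involved.

\section{Model and Result}\label{sec:model}
\subsection{Stochastic Burgers Equation}
Our limiting equation is
\begin{equation}\label{eq:SBE}
\partial_tu=\tfrac18\partial_x^2u-\gamma\partial_x(u^2)+\tfrac12\partial_x\dot W .
\end{equation}
Let $\rho_a^y$ be the Gaussian density with mean $y$ and variance $a$. For $u\in\mathcal S'(\R)$ and $\varphi\in\mathcal S(\R)$, put
\[
\Q^a(u;\varphi)=\int_\R\varphi'(y)\,u(\rho_a^y)^2\,dy .
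\]

\begin{definition}\label{def:energy}
A continuous $\mathcal S'(\R)$-valued process $u$ is a \emph{stationary energy solution} of \eqref{eq:SBE} if there is a continuous $\mathcal S'(\R)$-valued process $\mathcal A$ with the following properties, for all $\varphi\in\mathcal S(\R)$ and $T>0$.
\begin{enumerate}
\item Each $u_t$ is a white noise of variance one.
\item The process $\mathcal A(\varphi)$ has zero quadratic variation, and $\mathcal A_t(\varphi)$ is the limit in probability of $\gamma\int_0^t\Q^a(u_s;\varphi)ds$ as $a\to0$.
\item The process $u_t(\varphi)-u_0(\varphi)-\frac18\int_0^tu_s(\varphi'')ds-\mathcal A_t(\varphi)$ is a martingale in the filtration of $(u,\mathcal A)$, with quadratic variation $\frac t4(\varphi',\varphi')$.
\item The pair $(u_{T-t},\mathcal A_{T-t}-\mathcal A_T)_{t\le T}$ satisfies (3) in its own filtration.
\end{enumerate}
\end{definition}

\begin{proposition}[{\cite[Section 2]{GP}}]\label{prop:GP}
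The stationary energy solution on $\R$ is unique in law. It is the spatial derivative of the Cole-Hopf solution of the corresponding KPZ equation started from a two-sided Brownian motion.
\end{proposition}

\subsection{Model Description}
\begin{assumption}\label{ass}
The potential $V$ is a polynomial with $V(r)=\frac12r^2+\frac\alpha3r^3+O(r^4)$ at the origin and $\inf_{r\ne0}V(r)/r^2>0$. The variables $(\mu_j)_{j\in\Z}$ are independent, identically distributed and bounded, with mean zero and variance one.
\end{assumption}

Given a sequence $K=K_n\ge1$, we set
\begin{equation}\label{eq:scales}
\sigma^2=K/n,\qquad \beta=Kn^{-3/2},\qquad S=n^3/K,\qquad N=n^4 .
\end{equation}
Here $\sigma^2$ is the variance of the masses, $\beta^2$ is the temperature, and $n$ and $S$ are the units of length and time. The chain lives on a ring of $N$ sites, labelled by $-N/2<j\le N/2$. Its masses are $m_j=1+\sigma\mu_j$. When convenient we extend sequences on the ring, including $\mu$, periodically to $\Z$. The stretches $r_j$ and the velocities $v_j$ satisfy Newton's equations
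\begin{equation}\label{eq:newton}
\dot r_j=v_{j+1}-v_j,\qquad m_j\dot v_j=V_\beta'(r_j)-V_\beta'(r_{j-1}),
\end{equation}
where $V_\beta(r)=\beta^{-2}V(\beta r)$. The energy $H=\sum_j\big(\frac12m_jv_j^2+V_\beta(r_j)\big)$ is conserved, so solutions are global. We use $\tau$ for the time in \eqref{eq:newton}, and $s,t$ for macroscopic times.

\subsection{Invariant Measure and Static Estimates}
By Liouville's theorem, the product measure $\nu_n\propto e^{-H}dr\,dv$ is invariant. We start the chain from $\nu_n$, and $\E$ denotes the expectation with the masses fixed. Equivalently, $(\beta r,\beta v)$ is the chain with potential $V$ at temperature $\beta^2$.

All moments of $r_j$ and $v_j$ are bounded uniformly in $n$. By Taylor's theorem,
\begin{equation}\label{eq:taylor}
F_j:=V'_\beta(r_j)-r_j=\alpha\beta r_j^2+O(\beta^2)\quad\text{in every }L^p .
\end{equation}
Integration by parts gives $\E[V_\beta'(r_j)G]=\E[\partial_{r_j}G]$. In particular, $\E r_j=O(\beta)$ and $\E r_j^2=1+O(\beta)$. We put $\bar r_j=r_j-\E r_j$.

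For independent centered variables $Y_j$ with uniformly bounded moments, one has \cite{Wh}
\begin{equation}\label{eq:static}
\Big\|\sum a_jY_j\Big\|_p\le C\|a\|_{\ell^2},\qquad
\Big\|\sum a_{ij}\big(Y_iY_j-\E[Y_iY_j]\big)\Big\|_p\le C\|a\|_{\rm HS},
\end{equation}
where HS denotes the Hilbert-Schmidt norm. Apply the first bound to $\mu$, take a union bound over intervals and over a grid of $k$ with polynomially small spacing, and use the Borel-Cantelli lemma. Almost surely, for all large $n$, we obtain
\begin{equation}\label{eq:disorder}
\Big|\sum_{j\in I}\mu_je^{ikj}\Big|\le n^\epsilon|I|^{1/2}\quad\text{for all }k\in\R\text{ and all intervals with }|I|\le N .
\end{equation}
From now on we fix masses for which \eqref{eq:disorder} and Lemma \ref{lem:wkb} below hold.

\subsection{Main Result}
The time that sound needs to reach the site $j$ depends on the masses. We define it by $x_0=0$ and $x_j-x_{j-1}=(1+m_j)/2$, and we put $y_j(\tau)=(x_j-\tau)/n$. The fluctuation field of the right-moving sound mode is
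\[
\X_t^n(\varphi)=\frac1{\sqrt{2n}}\sum_j\big(\bar r_j-m_jv_j\big)(St)\;\varphi\big(y_j(St)\big),\qquad\varphi\in\mathcal S(\R).
\]

\begin{theorem}\label{thm:main}
There is a numerical constant $\epsilon>0$ with the following property. Suppose that Assumption \ref{ass} holds, that $K_n\to\infty$ and that $K_n\le n^\epsilon$. Then, for almost every $(\mu_j)$ and every $T>0$, the field $\X^n$ converges in distribution in $C([0,T],\mathcal S'(\R))$ to the stationary energy solution of \eqref{eq:SBE} with $\gamma=\alpha/(2\sqrt2)$.
\end{theorem}

\begin{remark}
By \eqref{eq:static}, all moments of $\X^n_t(\varphi)$ are bounded. Hence $\E[\X^n_t(\varphi)\X^n_0(\psi)]$ converges to the two-point function of \eqref{eq:SBE}. For $\alpha\neq0$, this function is a probability measure in the space variable, whose second moment is of order $t^{4/3}$ as $t\to\infty$ \cite{BQS}. The limiting sound peak therefore has the width $t^{2/3}$ predicted in \cite{vB,Sp}.
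\end{remark}

\begin{remark}
The lattice contributes a dispersive term $-(24K)^{-1}\partial_x^3u$, which the condition $K\to\infty$ removes. The upper bound on $K$ is a restriction of our proof, and we have not optimized $\epsilon$.
\end{remark}

\subsection{Example}
\begin{example}
The FPUT potential $V(r)=\frac12r^2+\frac\alpha3r^3+\frac{\alpha'}4r^4$ satisfies Assumption \ref{ass} when $2\alpha^2<9\alpha'$. Convexity is not needed. Symmetric signs $\mu_j=\pm1$ give a random mixture of two isotopes. For any $0<a\le\epsilon$, Theorem \ref{thm:main} applies with mass variance $n^{-1+a}$ and temperature $n^{-3+2a}$, on lengths of order $n$ and times of order $n^{3-a}$.
\end{example}

\subsection{Proof Outline}
Macroscopic times lie in $[0,T]$, and $TS\le n^3/2$ for large $n$. We drop the superscript $n$ and set
\[
\theta=n^{-1+4\epsilon},\qquad \ell=n^{1+10\epsilon},\qquad \delta=n^{-3/4}.
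\]
For pairs $\phi=(\phi^r,\phi^v)$ of sequences, let
\[
\langle\phi,\psi\rangle=\sum_j\big(\phi^r_j\psi^r_j+m_j\phi^v_j\psi^v_j\big),\qquad|\phi|^2=\langle\phi,\phi\rangle,\qquad
\sA\phi=(\nabla^+\phi^v,\;m^{-1}\nabla^-\phi^r).
\]
The operator $\sA$ is antisymmetric, so the harmonic flow $U_\tau=e^{\tau\sA}$ is orthogonal. With $\xi=(\bar r,v)$ and $\bar F=(F-\E F,0)$, the equations \eqref{eq:newton} read $\dot\xi=\sA(\xi+\bar F)$. Thus, for a time-dependent $\phi$,
\begin{equation}\label{eq:pairing}
\frac d{d\tau}\langle\xi,\phi\rangle=\langle\xi,\dot\phi-\sA\phi\rangle-\langle\bar F,\sA\phi\rangle .
\end{equation}
The static estimates give
\begin{equation}\label{eq:static2}
\|\langle\xi,\phi\rangle\|_p+\beta^{-1}\|\langle\bar F,\phi\rangle\|_p\le C|\phi|,\qquad
\E\big[\langle\xi,\phi\rangle\langle\xi,\psi\rangle\big]=\langle\phi,\psi\rangle+O(\beta|\phi||\psi|).
\end{equation}

The first dynamical estimate deals with the short waves.

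\begin{proposition}[One-block estimate]\label{prop:block}
There is a numerical constant $c_*\ge4$ such that the following holds. If $g$ is supported in $[-n^{2\epsilon},n^{2\epsilon}]$, $|g|,|g'|\le1$, and $h$ is an integer with $|h|\le1/\theta$, then
\[
\Var\Big(\int_s^t\sum_j\big[g(y_j)\,r_j(r_{j+h}-r_j)\big](St')\,dt'\Big)\le Cn^{c_*\epsilon}(t-s)\,(|h|/n)^{1/2}.
\]
\end{proposition}

Put $\Lambda=n^{18c_*\epsilon}$. We call an $n$-dependent function $f$ \emph{admissible} if
\[
|f^{(i)}(y)|\le C_{i,q}\Lambda^{i+c}(1+n^{-\epsilon}|y|)^{-q}\quad\text{for all }i,q\ge0,
\]
with a numerical constant $c$. Fixed Schwartz functions are admissible, and so is $\rho_a^y$ for $\Lambda^{-2}\le a\le1$ and $|y|\le n^\epsilon$. An admissible function can be cut off to $[-n^{2\epsilon},n^{2\epsilon}]$ with negligible error.

Let $\phi_\tau[f]=(2n)^{-1/2}\big(f(y_j(\tau)),-f(y_j(\tau))\big)_j$, so that $\X_t(f)=\langle\xi(St),\phi_{St}[f]\rangle$. For admissible $f,g$, a Riemann sum gives
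\begin{equation}\label{eq:riemann}
\langle\phi_\tau[f],\phi_\tau[g]\rangle=\frac1n\sum_j(x_j-x_{j-1})f(y_j)g(y_j)=(f,g)+O_*(n^{-1}).
\end{equation}
Since $S\beta=n^{3/2}$, the expansion \eqref{eq:taylor} shows that the nonlinear part of the drift is
\begin{equation}\label{eq:N}
\mathcal N_t(f):=\frac Sn\langle\bar F(St),\phi_{St}[f']\rangle=\frac\alpha{\sqrt2}\sum_jf'(y_j)\big(r_j^2-\E r_j^2\big)+O_*(n^{-1}).
\end{equation}
In particular $\mathcal N_t(f)=O_*(n^{1/2})$. We put $\B_{s,t}(f)=\int_s^t\mathcal N_{t'}(f)dt'$ and $\D_\pm=\frac18\partial^2\pm\frac1{24K}\partial^3$, and define
\begin{equation}\label{eq:M}
\M^\pm_{s,t}(f)=\pm\big(\X_t(f)-\X_s(f)-\B_{s,t}(f)\big)-\int_s^t\X_{t'}(\D_\pm f)\,dt' .
\end{equation}
These are the candidates for the forward and the backward martingale.

Let $\mathcal G^<_t$ be the $\sigma$-field generated by $\xi_j(St)$ for $j\le St+\ell$, and let $\mathcal G^>_t$ be the one generated by $\xi_j(St)$ for $j\ge St-\ell$. Consider a random variable $G$ whose $L^p$ norms are polynomially bounded in $n$. We say that $G$ \emph{belongs to the past of $t$} if $G-\E[G|\mathcal G^<_{t'}]$ is negligible for all $t'\in[t,T]$. It \emph{belongs to the future of $t$} if $G-\E[G|\mathcal G^>_{t'}]$ is negligible for all $t'\in[0,t]$. Both properties are preserved by sums of polynomially many terms, by integration over a parameter, by products and by Lipschitz functions.

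\begin{proposition}[Locality]\label{prop:local}
For admissible $f$, the variables $\X_s(f)$ and $\mathcal N_s(f)$ belong to the past of every $t\ge s$ and to the future of every $t\le s$.
\end{proposition}

\begin{proposition}[Approximate martingale property]\label{prop:mart}
Let $f,g$ be admissible, $0\le t-s\le\delta$ and $p>1$. Then
\begin{equation}\label{eq:Msize}
\|\M^\pm_{s,t}(f)\|_p\le C\delta^{1/2}(f',f')^{1/2}+O_*(n^{-1/2}).
\end{equation}
If $G$ belongs to the past of $s$, then, up to a negligible error,
\begin{equation}\label{eq:Morth}
\big|\E[G\,\M^+_{s,t}(f)]\big|+\Big|\E\Big[G\Big(\M^+_{s,t}(f)\M^+_{s,t}(g)-\frac{t-s}4(f',g')\Big)\Big]\Big|\le O_*(n^{-1})\|G\|_p .
\end{equation}
The same bound holds for $\M^-$ if $G$ belongs to the future of $t$.
\end{proposition}

The errors in \eqref{eq:Morth} add up to $O_*(n^{-1/4})$ over $O(1/\delta)$ steps. Note also that \eqref{eq:N}, \eqref{eq:M} and \eqref{eq:Msize} give
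\begin{equation}\label{eq:Xinc}
\X_t(f)-\X_s(f)=O_*(n^{-1/4})\qquad\text{for }0\le t-s\le\delta .
\end{equation}

\section{The Second-order Boltzmann-Gibbs Principle}\label{sec:BG}
We begin with a bound for short times.

\begin{lemma}\label{lem:short}
For fixed $\varphi\in\mathcal S(\R)$, we have $\E[\B_{s,t}(\varphi)^2]\le Cn^{c_*\epsilon}(t-s)^{4/3}$. For admissible $f$, we have $\E[\B_{s,t}(f)^2]=O_*((t-s)^{4/3})$.
\end{lemma}
\begin{proof}
We may assume $t-s\le1$. Let $h_0=\lfloor(t-s)^{2/3}/\theta\rfloor$. If $h_0=0$, the static bound $Cn(t-s)^2$ suffices. Otherwise, replace $r_j^2$ in \eqref{eq:N} by $h_0^{-1}\sum_{h=1}^{h_0}r_jr_{j+h}$. The resulting quadratic form has variance at most $Cn/h_0$, by \eqref{eq:static}. With Proposition \ref{prop:block} we get
\[
\E[\B_{s,t}(\varphi)^2]\le Cn^{c_*\epsilon}(t-s)(h_0/n)^{1/2}+C(t-s)^2n/h_0,
\]
which proves the first claim. For admissible $f$, the constants are multiplied by $O_*(1)$.
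\end{proof}

\begin{theorem}[The second-order Boltzmann-Gibbs principle]\label{thm:BG}
For fixed $\varphi\in\mathcal S(\R)$ and $\Lambda^{-2}\le a\le1$,
\[
\E\Big[\Big(\B_{s,t}(\varphi)-\gamma\int_s^t\Q^a(\X_{t'};\varphi)\,dt'\Big)^2\Big]\le C(t-s)\sqrt a+Cn^{-8c_*\epsilon}.
\]
\end{theorem}
\begin{proof}
In all integrals against $\varphi(y)dy$ or $\varphi'(y)dy$, the region $|y|>n^\epsilon$ is negligible, and we omit it. By \eqref{eq:static2}, \eqref{eq:riemann} and $\int\varphi'=0$, the mean of $\Q^a(\X_t;\varphi)$ is $O_*(n^{-1})$. It is therefore enough to bound the variance. Put $a_0=\Lambda^{-2}$.

\emph{Step 1: short waves.}
Consider the weights $\pi_h=n^{-1}\rho^0_{2a_0}(h/n)$, $h\in\Z$. Up to negligible errors, they sum to one and are supported in $|h|\le1/\theta$. We average Proposition \ref{prop:block} over $h$ by Minkowski's inequality. This replaces $r_j^2$ in the time integral of \eqref{eq:N} by $\sum_h\pi_hr_jr_{j+h}$, with an error of variance at most $Cn^{c_*\epsilon}\Lambda^{-1/2}=Cn^{-8c_*\epsilon}$.

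Let $\mathcal R_t(f)=n^{-1/2}\sum_j\bar r_jf(y_j)$, evaluated at time $St$. Then $\Q^a(\mathcal R_t;\varphi)$ is the quadratic form in $\bar r$ with kernel
\begin{equation}\label{eq:kernel}
\frac1n\,\rho^0_{2a}(y_i-y_j)\,(\varphi'*\rho^0_{a/2})\Big(\frac{y_i+y_j}2\Big).
\end{equation}
Since $y_i-y_j=(1+O(\sigma))(i-j)/n$, this kernel with $a=a_0$ differs from $\varphi'(y_j)\pi_{i-j}$ by at most $C(\sigma+\Lambda^{-1})\Lambda^{1/2}$ in Hilbert-Schmidt norm. Replacing $r$ by $\bar r$ costs a variance $O(\beta^2n)$. By \eqref{eq:static} we conclude that
\[
\Var\Big(\B_{s,t}(\varphi)-\frac\alpha{\sqrt2}\int_s^t\Q^{a_0}(\mathcal R_{t'};\varphi)\,dt'\Big)\le Cn^{-8c_*\epsilon}.
\]

\emph{Step 2: the opposite sound mode.}
Define $\Y_t$ as $\X_t$, in the same frame, with $\bar r_j+m_jv_j$ in place of $\bar r_j-m_jv_j$. Then $\mathcal R=(\X+\Y)/\sqrt2$. We show that the terms containing $\Y$ are, up to small errors, in the range of the generator. By \eqref{eq:pairing}, \eqref{eq:static2} and $m_j=1+O_*(n^{-1/2})$,
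\begin{equation}\label{eq:transport}
\frac nS\frac d{dt}\X_t(f)=O_*(n^{-1/2}),\qquad\frac nS\frac d{dt}\Y_t(g)=-2\Y_t(g')+O_*(n^{-1/2}).
\end{equation}
Here the errors depend only on derivatives of $f$ and $g$. It follows that
\[
\frac nS\frac d{dt}\int\varphi(y)\Y_t(\rho^y_{a_0})^2dy=-2\Q^{a_0}(\Y_t;\varphi)+O_*(n^{-1/2}).
\]
For the mixed term, take $f=\rho^y_{a_0}$, and let $g$ be the Schwartz function with $g'=f-\rho^y_{\sqrt n}$. Then \eqref{eq:transport} applies to $g$. By \eqref{eq:static2}, $\Y_t(g)=O_*(n^{1/8})$ and $\Y_t(\rho^y_{\sqrt n})=O_*(n^{-1/8})$. Hence
\[
\frac nS\frac d{dt}\big(\X_t(f)\Y_t(g)\big)=-2\X_t(f)\Y_t(f)+O_*(n^{-1/8}).
\]
We integrate both identities in time and use $n/S=O_*(n^{-2})$. This gives
\[
\int_s^t\Big(\Q^{a_0}(\mathcal R_{t'};\varphi)-\tfrac12\Q^{a_0}(\X_{t'};\varphi)\Big)dt'=O_*(n^{-1/8}).
\]

\emph{Step 3: from $a_0$ to $a$.}
We use a discrete form of the forward-backward martingale argument \cite{LZ,GuJ}. Divide $[s,t]$ by points $t_k$ into $O(1/\delta)$ steps of length at most $\delta$, and write $\M_k^\pm=\M^\pm_{t_k,t_{k+1}}$. For admissible $f$, \eqref{eq:M} gives
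\begin{align*}
\X_{t_k}(f)\M_k^+(f)+\X_{t_{k+1}}(f)\M_k^-(f)
&=-\frac14\X_{t_k}(f)\int_{t_k}^{t_{k+1}}\X_{t'}(f'')dt'-\M_k^-(f)^2\\
&\quad+\Big(\B_{t_k,t_{k+1}}(f)-\int_{t_k}^{t_{k+1}}\X_{t'}(\D_-f)dt'\Big)\M_k^-(f).
\end{align*}
With overwhelming probability, $|\M_k^-(f)|$ is bounded by a constant of size $O_*(\delta^{1/2})$. By Lemma \ref{lem:short}, the last line thus has $L^2$ norm $O_*(\delta^{7/6})=O_*(\delta n^{-1/8})$. By \eqref{eq:Xinc}, we may replace $\X_{t_k}(f)$ by $\X_{t'}(f)$ in the first term on the right, with error $O_*(\delta n^{-1/4})$. Finally, the sum over $k$ of $\M_k^-(f)^2-\frac14(t_{k+1}-t_k)(f',f')$ has second moment $O_*(n^{-1/4})$. Indeed, each diagonal term is $O_*(\delta^2)$, and each off-diagonal term is $O_*(\delta n^{-1})$ by Propositions \ref{prop:local} and \ref{prop:mart}.

Now take $f=\rho_b^y$ and integrate against the signed measure $\Pi(df)=\varphi'(y)\,dy\,db$, where $a_0\le b\le a$. We have $\partial_b\X(\rho_b^y)^2=\X(f)\X(f'')$, and the constant $(f',f')$ drops out because $\int\varphi'=0$. Thus, up to an error of $L^2$ norm $O_*(n^{-1/8})$,
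\[
-\frac14\int_s^t(\Q^a-\Q^{a_0})(\X_{t'};\varphi)\,dt'=\sum_k\int\big(\X_{t_k}(f)\M_k^+(f)+\X_{t_{k+1}}(f)\M_k^-(f)\big)\Pi(df).
\]
Let $\Sigma_k$ be the sum of the terms with $\M^+$ up to time $t_k$, and let $A=\max_k\|\Sigma_k\|_2$. We expand $\Sigma_{k+1}^2-\Sigma_k^2$. We apply \eqref{eq:Morth} with $p=3/2$ and $G=\Sigma_k\X_{t_k}(f)$ to the cross term, and with $G=\X_{t_k}(f)\X_{t_k}(g)$ to the square. Summing over $k$ yields
\[
A^2\le\frac{t-s}4\iint|(f,g)(f',g')|\,|\Pi|(df)\,|\Pi|(dg)+O_*(n^{-1/4})(1+A).
\]
For $f=\rho_b^y$ and $g=\rho_{b'}^{y'}$, the integrand is $|\rho^0_{b+b'}(\rho^0_{b+b'})''|(y-y')$. Its integral in $y'$ is $C(b+b')^{-3/2}$, so the double integral is at most $C\sqrt a$. Hence $A^2\le C(t-s)\sqrt a+O_*(n^{-1/4})$. The terms with $\M^-$ are treated in the same way, summing backward in time. The three steps together prove the theorem.
\end{proof}

\section{Tightness}\label{sec:tight}
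By Mitoma's criterion \cite{Mi}, it is enough to prove tightness in $C([0,T],\R)$ for each fixed $\varphi\in\mathcal S(\R)$. We treat the terms of \eqref{eq:M} separately, using the Kolmogorov-Chentsov criterion.

\subsection{Fixed Times and the Linear Part}
The variable $\X_t(\varphi)$ is a sum of independent centered terms with coefficients $O(n^{-1/2})$. Its variance tends to $(\varphi,\varphi)$ by \eqref{eq:static2} and \eqref{eq:riemann}. By Lyapunov's central limit theorem, $\X_t$ converges to white noise for each $t$. Moreover, $\|\int_s^t\X_{t'}(\D_\pm\varphi)dt'\|_2\le C(t-s)$, so the linear part is tight.

\subsection{Martingale Part}
Let $p\ge4$ be even, and suppose first that $t-s\ge\delta$. Divide $[s,t]$ into steps of length between $\delta/2$ and $\delta$, and let $A_k=\E[\M^+_{s,t_k}(\varphi)^p]$. We use $(x+y)^p\le x^p+px^{p-1}y+C(x^{p-2}y^2+y^p)$. Proposition \ref{prop:mart} and H\"older's inequality give
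\[
A_{k+1}\le A_k+C\delta\big(A_k^{1-1/p}+A_k^{1-2/p}\big)+C\delta^{p/2}.
\]
Summing over $k$, we get $\max_kA_k\le C(t-s)^{p/2}$. If $t-s\le\delta$, then \eqref{eq:Msize} and \eqref{eq:transport} give
\[
\|\M^+_{s,t}(\varphi)\|_p\le C\min\{\delta^{1/2},n^2(t-s)\}\le C(t-s)^{1/8}.
\]
In both cases $\E[\M^+_{s,t}(\varphi)^{10}]\le C(t-s)^{5/4}$. The same argument applies to $\M^-$.

\subsection{Nonlinear Part}
We claim that
\begin{equation}\label{eq:Bholder}
\E[\B_{s,t}(\varphi)^2]\le C(t-s)^{7/6}.
\end{equation}
For $t-s\le n^{-6c_*\epsilon}$, this follows from Lemma \ref{lem:short}. Otherwise, apply Theorem \ref{thm:BG} with $a=\min\{1,t-s\}$. By \eqref{eq:static} and \eqref{eq:kernel}, we have $\E[\Q^a(\X_t;\varphi)^2]\le Ca^{-1/2}$. Therefore $\E[\B_{s,t}(\varphi)^2]\le C(t-s)^{3/2}+Cn^{-8c_*\epsilon}$, which again gives \eqref{eq:Bholder}. Thus the pair $(\X,\B_{0,\cdot})$ is tight.

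\section{Identification of Limit Points}\label{sec:id}
Let $(u,\mathcal A)$ be a limit point of $(\X,\B_{0,\cdot})$, taken along a diagonal subsequence so that it is defined for all times. We check the four conditions of Definition \ref{def:energy}.

Condition (1) was proved in Section \ref{sec:tight}. The bound \eqref{eq:Bholder} passes to the limit, so $\mathcal A(\varphi)$ has zero quadratic variation. For fixed $a$, the functional $\Q^a(\cdot\,;\varphi)$ is a quadratic form with a Schwartz kernel. Theorem \ref{thm:BG} and Fatou's lemma therefore give
\[
\E\Big[\Big(\mathcal A_t(\varphi)-\gamma\int_0^t\Q^a(u_s;\varphi)ds\Big)^2\Big]\le Ct\sqrt a .
\]
This proves (2).

Since $K\to\infty$, the third derivative in $\D_\pm$ disappears, and $\M^+_{0,\cdot}(\varphi)$ converges to the process in (3). Fix $s<t$. Let $G$ be a bounded Lipschitz function of finitely many variables $\X_{s_i}(\varphi_i)$ and $\B_{0,s_i}(\varphi_i)$ with $s_i\le s$. Divide $[s,t]$ into $O(1/\delta)$ steps as before. By Proposition \ref{prop:local}, both $G$ and $G\M^+_{s,t_k}(\varphi)$ belong to the past of $t_k$. Summing \eqref{eq:Morth} over the steps, we obtain
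\[
\E[G\M^+_{s,t}(\varphi)]=O_*(n^{-1/4}),\qquad
\E\Big[G\Big(\M^+_{s,t}(\varphi)^2-\frac{t-s}4(\varphi',\varphi')\Big)\Big]=O_*(n^{-1/4}).
\]
The moment bounds of Section \ref{sec:tight} allow us to pass to the limit, which proves (3). Condition (4) follows in the same way from $\M^-$, with $G$ a function of $\X_{t_i}(\varphi_i)$ and $\B_{t_i,T}(\varphi_i)$ for $t_i\ge t$. Proposition \ref{prop:GP} now gives Theorem \ref{thm:main}. It remains to prove Propositions \ref{prop:block}, \ref{prop:local} and \ref{prop:mart}.

\section{Response Estimate along the Sound Ray}\label{sec:resp}
\subsection{A Weighted Resolvent Bound}
In this subsection and the next we work on $\Z$, with periodic masses, and $\|\cdot\|$ is the $\ell^2$ norm or the operator norm. For $0<\vartheta\le1/2$, let
\[
[f]_\vartheta^2=\frac1{2\pi}\int_{-\pi}^\pi(\vartheta+|k|)\,|\hat f(k)|^2dk .
\]

\begin{lemma}\label{lem:mult}
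If $|\sum_{j\in I}b_j|\le B|I|^{1/2}$ for all intervals with $|I|\le1/\vartheta$, then
\[
\Big|\sum_jb_jf_jg_j\Big|\le CB\vartheta^{-1/2}\log(1/\vartheta)\,[f]_\vartheta[g]_\vartheta .
\]
\end{lemma}
\begin{proof}
Assume $[f]_\vartheta=[g]_\vartheta=1$. Then $\|f\|\le\vartheta^{-1/2}$ and $\|f_{\cdot+h}-f\|\le C|h|^{1/2}$, and the same holds for $g$. Let $E_i$ denote averaging over dyadic blocks of length $2^i$. We get
\[
\|fg\|_{\ell^1}\le\vartheta^{-1},\qquad\|(1-E_i)(fg)\|_{\ell^1}\le C2^{i/2}\vartheta^{-1/2}.
\]
Let $i_0$ be the largest integer with $2^{i_0}\le1/\vartheta$, so that $|E_ib|\le B2^{-i/2}$ for $i\le i_0$. Write $b=E_{i_0}b+\sum_{i<i_0}(E_i-E_{i+1})b$. Pair the first term with $fg$, and the $i$-th term with $(1-E_{i+1})(fg)$. Each term contributes at most $CB\vartheta^{-1/2}$.
\end{proof}

Let $\lambda=\theta+2\theta^3$ and $\Delta_\theta=e^{\theta j}\Delta e^{-\theta j}$. Let $\sD$ be the Fourier multiplier with symbol $\theta+|k|$.

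\begin{lemma}\label{lem:res}
For $\Re z\ge\lambda$, the operator $z^2m-\Delta_\theta$ has a bounded inverse $\mathsf G(z)$, and
\[
\|\sD^{3/2}\mathsf G(z)\sD^{3/2}\|\le C\theta^{-1},\qquad\|z\sD^{3/2}\mathsf G(z)\|\le C\theta^{-3/2}.
\]
\end{lemma}
\begin{proof}
The symbol of $z^2-\Delta_\theta$ is $P=(z-\Omega)(z+\Omega)$, where
\[
\Omega=2\sinh(\theta/2)\cos(k/2)-2i\cosh(\theta/2)\sin(k/2).
\]
Note that $|\Omega|$ is comparable to $\theta+|k|$, that $\Re\Omega\ge0$, and that
\begin{equation}\label{eq:gap}
\Re z-\Re\Omega\ge\theta^3+\theta(1-\cos(k/2)).
\end{equation}

Suppose first that $|z|\ge1$. We have
\[
2\Re(\bar zP)=\Re(z-\Omega)|z+\Omega|^2+\Re(z+\Omega)|z-\Omega|^2 .
\]
If $|k|\le1/4$, then $|z-\Omega|\ge|z|/2$. If $|k|\ge1/4$, then $\Re(z\pm\Omega)\ge C^{-1}\Re z$. In both cases $\Re(\bar zP)\ge C^{-1}|z|^2\Re z$. The masses add $\sigma\mu|z|^2\Re z$ to the real part of $\bar z(z^2-\Delta_\theta)$, and this can be absorbed. Hence $\mathsf G(z)$ exists and $\|\mathsf G(z)\|\le C/(\theta|z|)$, which gives both bounds.

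Suppose now that $|z|\le1$. Define $k_z\in[0,\pi/3]$ by $2\cosh(\theta/2)\sin(k_z/2)=|\Im z|$. The larger of the two factors $|z\pm\Omega|$ is at least $\max\{|z|,|\Omega|\}$. The smaller one is at least each of $\Re z-\Re\Omega$, $\big||z|-|\Omega|\big|$ and $\big||\Im z|-|\Im\Omega|\big|$. We use the second of these if $|\Omega|\le|z|/2$, and \eqref{eq:gap} otherwise. Together with the third, this yields
\begin{equation}\label{eq:P}
C|P|\ge\theta(|z|+\theta+|k|)^3,\qquad C|P|\ge|z|\big(\vartheta+\big||k|-k_z\big|\big),\quad\text{where }\vartheta=\theta|z|^2 .
\end{equation}
Given $Y\in\ell^2$, split $|P|^{-1/2}Y$ according to the sign of $k$, and write the two parts as $e^{\pm ik_zj}f_\pm$. By \eqref{eq:P}, $[f_\pm]_\vartheta\le C|z|^{-1/2}\|Y\|$. Since $1/\vartheta\le n^3$, the bound \eqref{eq:disorder} allows us to apply Lemma \ref{lem:mult} to $\mu_j$ and to $\mu_je^{\pm2ik_zj}$. We obtain
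\[
\big\||P|^{-1/2}z^2\sigma\mu\,|P|^{-1/2}\big\|\le C|z|\sigma n^\epsilon\vartheta^{-1/2}\log n=C\sigma n^\epsilon\theta^{-1/2}\log n\longrightarrow0 .
\]
By a Neumann series, $\mathsf G(z)$ exists and $\||P|^{1/2}\mathsf G(z)|P|^{1/2}\|\le2$. The first bound in \eqref{eq:P} shows that $\|\sD^{3/2}|P|^{-1/2}\|\le C\theta^{-1/2}$ and $\|z|P|^{-1/2}\|\le C\theta^{-1}$, which completes the proof.
\end{proof}

\subsection{The Difference of Two Trajectories}
Consider the linear system
\begin{equation}\label{eq:lin}
\dot{\mathsf r}=\nabla^+(\mathsf v+\Psi),\qquad m\dot{\mathsf v}=\nabla^-\big((1+b)\mathsf r\big)
\end{equation}
on a bounded time interval. We assume that at each time
\begin{equation}\label{eq:b}
\Big|\sum_{j\in I}b_j(\tau)\Big|\le n^\epsilon\beta|I|^{1/2}\quad\text{for all intervals with }|I|\le n .
\end{equation}

\begin{proposition}\label{prop:resp}
Assume \eqref{eq:b}, and let $w_j(\tau)$ be a constant multiple of $e^{\theta j-\lambda\tau}$.
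\begin{enumerate}
\item If the initial data vanish and $\Psi$ is bounded with finite support, then
\[
\int\|\sD^{1/2}w\mathsf r\|^2d\tau\le C\theta^{-3}\int\|w\Psi\|^2d\tau .
\]
\item If $\Psi=0$ and the data at some time $\tau'$ is a unit vector supported at the site $i$, then
\[
|\mathsf r_j(\tau)|+|\mathsf v_j(\tau)|\le Cn^5\exp\big(\lambda|\tau-\tau'|-\theta|j-i|\big).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Take zero data at time $0$, and allow an extra source $f$ in the second equation of \eqref{eq:lin}. Extend $b,\Psi,f$ by zero to all later times. Let $q=\int_0^\tau(\mathsf v+\Psi)$, so that $\mathsf r=\nabla^+q$. The norm $\|e^{\theta j}q\|$ grows at most exponentially. For large $\Re z$, the Laplace transforms in time satisfy
\[
(z^2m-\Delta)\tilde q=zm\tilde\Psi+\nabla^-\widetilde{b\mathsf r}+\tilde f .
\]
The sources have compact support in time. By Lemma \ref{lem:res} and the Paley-Wiener theorem, we may therefore use Plancherel's identity on the line $\Re z=\lambda$. The symbols of $e^{\theta j}\nabla^\pm e^{-\theta j}$ are bounded by $C(\theta+|k|)$. With norms in $L^2(\R_+;\ell^2)$, we get
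\[
\|\sD^{3/2}wq\|\le C\theta^{-3/2}\|w\Psi\|+C\theta^{-1}\|\sD^{-1/2}bw\mathsf r\|+C\theta^{-5/2}\|wf\| .
\]
By Lemma \ref{lem:mult}, the middle term is at most $Cn^\epsilon\beta\theta^{-3/2}\log n\,\|\sD^{1/2}w\mathsf r\|$. The prefactor tends to zero, and $\|\sD^{1/2}w\mathsf r\|\le C\|\sD^{3/2}wq\|$. Hence this term can be absorbed, which proves (1).

For (2), the hypotheses are invariant under translations, reflection and time reversal. We may thus take $i=0$, $\tau'=0$ and $j,\tau\ge0$. Write $\mathsf r=\nabla^+q$, where $\dot q=\mathsf v$ and $q(0)=-\mathsf r_0(0)\mathbf 1_{j\le0}$. For $\tau\le1$, the norms of $e^{\theta j}q$ and $e^{\theta j}\dot q$ are at most $C\theta^{-1/2}$. Multiply $q$ by a smooth function of time that vanishes near $0$ and equals $1$ for $\tau\ge1$. This gives a solution with zero data and a source satisfying $\|wf\|\le C\theta^{-1/2}$, where $w=e^{\theta j-\lambda\tau}$. The estimate above gives $\|wq\|\le C\theta^{-9/2}$. The equation $m\ddot q=\nabla^-((1+b)\nabla^+q)$ gives the same bound for $w\ddot q$. Sobolev's inequality on unit time intervals then bounds $wq$ and $w\dot q$ pointwise.
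\end{proof}

We have $\theta^3n^3=n^{12\epsilon}$ and $\theta\ell=n^{14\epsilon}$. Hence the bound in (2) is negligible, even after summation over the sites, in the region
\begin{equation}\label{eq:cone}
|\tau-\tau'|\le n^3,\qquad|j-i|\ge|\tau-\tau'|+\ell/2 .
\end{equation}

We call a trajectory \emph{regular} on a time interval if, at all times in it, $|\sum_{j\in I}r_j|\le n^{\epsilon/2}|I|^{1/2}$ for all intervals with $|I|\le n$. The difference of two solutions with stretches $r,r'$ solves \eqref{eq:lin} with $\Psi=0$ and
\begin{equation}\label{eq:bdef}
b_j=\frac{V'_\beta(r'_j)-V'_\beta(r_j)}{r'_j-r_j}-1 .
\end{equation}
If both are regular, then $b_j=\alpha\beta(r_j+r_j')+O(\beta^2n^\epsilon)$, so \eqref{eq:b} holds.

A stationary trajectory is regular on any given interval of length $n^3$ with overwhelming probability. Indeed, by \eqref{eq:static} and a union bound, the required inequalities hold with an extra factor $1/2$ on a time grid of spacing $n^{-5}$. Between grid points we use $|\dot r_j|\le C\sqrt H$, and the fact that $H\le n^5$ with overwhelming probability.

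\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $s\le t'\le T$. At time $St'$, resample the coordinates $j>St'+\ell$ independently from $\nu_n$, and let $\xi'$ be the trajectory through the new configuration. It is again stationary, so $\xi$ and $\xi'$ are both regular with overwhelming probability. The resampled sites and their periodic copies are at distance at least $S(t'-s)+\ell/2$ from the window $|j-Ss|\le\ell/2$. By \eqref{eq:cone}, the difference $\xi'(Ss)-\xi(Ss)$ is negligible in this window.

By \eqref{eq:disorder}, we have
\begin{equation}\label{eq:xj}
|x_j-j|\le n^{1+2\epsilon}\qquad\text{for }|j|\le n^3 .
\end{equation}
So $f(y_j(Ss))$ and $f'(y_j(Ss))$ are negligible outside the window. Thus $\X_s(f)$ and $\mathcal N_s(f)$ change by a negligible amount under the resampling. Averaging over the resampled coordinates gives the claim for $\mathcal G^<_{t'}$. For $t'\le s$, we resample the coordinates $j<St'-\ell$ instead.
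\end{proof}

\subsection{Proof of the One-block Estimate}
\begin{proof}[Proof of Proposition \ref{prop:block}]
We take $h>0$. For $h<0$, one replaces the sum in \eqref{eq:Psi} below by $-(r_{j+h}+\dots+r_{j-1})$. The parameter $\Lambda$ plays no role in this proof.

\emph{Step 1: reduction.}
Split $g$ by a partition of unity into $O(n^{6\epsilon})$ pieces. Each piece is bounded by one, is supported in an interval of length $1/(n\theta)$, and has derivative at most $Cn\theta$. Split $[Ss,St]$ into $O(n^{12\epsilon})$ intervals of length $L\le\theta^{-3}$. Let $\chi_j(\tau)$ be one piece evaluated at $y_j(\tau)$. It is enough to prove that, on one interval $[\tau_0,\tau_0+L]$,
\begin{equation}\label{eq:goal}
\Var\Big(\int\sum_j\chi_jr_j(r_{j+h}-r_j)\,d\tau\Big)=O_*(B),\qquad B=Ln^3(h/n)^{1/2}.
\end{equation}
For $L\le1$ this follows from \eqref{eq:static}, so we assume $L\ge1$.

Define $\Psi$, a matrix $A_\tau$ and an observable $\Gamma_\tau$ by
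\begin{equation}\label{eq:Psi}
\Psi_j=\chi_j(r_j+\dots+r_{j+h-1}),\qquad A_\tau r=\nabla^+\Psi,\qquad
\Gamma_\tau(r)=\sum_jV'_\beta(r_j)(A_\tau r)_j-\operatorname{tr}A_\tau .
\end{equation}
By integration by parts, $\Gamma_\tau$ is centered under $\nu_n$. We have
\[
(A_\tau r)_j=\chi_j(r_{j+h}-r_j)+(\nabla^+\chi_j)(r_{j+1}+\dots+r_{j+h}),\qquad|\nabla^+\chi_j|\le C\theta .
\]
Hence $\|A_\tau\|\le C$, and the entries of $A_\tau$ are supported in $J_\tau\times J_\tau$ for an interval $J_\tau$ of length $C/\theta$. The second part of $A_\tau$ has Hilbert-Schmidt norm at most $C(\theta h)^{1/2}$. Also $\sum_jF_j(A_\tau r)_j=O_*(\beta n)=O_*(n^{-1/2})$. So $\Gamma_\tau$ differs from the integrand in \eqref{eq:goal} by a variable of variance $O_*(h/n)$. Since $L^2h/n\le B$, it suffices to bound the second moment of $\int\Gamma_\tau d\tau$.

\emph{Step 2: a fluctuation-response identity.}
Let $\eta=n^{-30}$. Add the term $\eta A_\tau r$ to the first equation of \eqref{eq:newton}. Let $(r^\eta,v^\eta)$ be the solution that agrees with the stationary trajectory at time $\tau_0$, and put $I^\eta(\tau)=\int_{\tau_0}^\tau\Gamma(r^\eta)$. Along this flow, $dH/d\tau=\eta\sum_jV_\beta'(r_j)(A_\tau r)_j$, and the divergence of the vector field is $\eta\operatorname{tr}A_\tau$.

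Since $V$ is a polynomial with $V(r)\ge C^{-1}r^2$, we have $|V_\beta'(r)r'|\le C(V_\beta(r)+V_\beta(r'))$. The absolute values of the entries of $A_\tau$ sum to at most $Cn$. Therefore $|dH/d\tau|\le C\eta nH$. The energy thus stays below $2H_0$, where $H_0$ is its initial value, and $|I^\eta|\le Cn^4(H_0+1)$. As $\E e^{H_0/N}\le C$, we get $\|I^\eta\|_p\le Cn^8$ and $\E e^{4\eta|I^\eta|}\le C$.

The change of variables formula gives, for every observable $G\ge0$,
\begin{equation}\label{eq:jar}
\E\big[G(r^\eta(\tau),v^\eta(\tau))\,e^{-\eta I^\eta(\tau)}\big]=\int G\,d\nu_n .
\end{equation}
By the Cauchy-Schwarz inequality, $\E G(r^\eta(\tau),v^\eta(\tau))\le C\|G\|_{L^2(\nu_n)}$. Thus all static bounds remain valid for the perturbed trajectory. In particular, it is regular with overwhelming probability, by the same argument as before. Now write $I^\eta=I^\eta(\tau_0+L)$, take $G=1$ in \eqref{eq:jar}, and expand the exponential. Since $\E I^0=0$,
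\begin{equation}\label{eq:FDT}
\E[(I^\eta)^2]=\frac2\eta\,\E[I^\eta-I^0]+O(\eta n^{24}).
\end{equation}

\emph{Step 3: the response.}
We work on the event that both trajectories are regular, since its complement contributes a negligible amount. Their difference solves \eqref{eq:lin} on the ring, with $b$ given by \eqref{eq:bdef} and with source $\eta\Psi(r^\eta)$. It is the periodization of the solution $(\mathsf r,\mathsf v)$ on $\Z$ driven by a single copy of the source. By Duhamel's formula and \eqref{eq:cone}, the other copies are negligible on $J_\tau$.

By \eqref{eq:disorder}, $x_j-j$ varies by at most $C\sigma n^\epsilon\theta^{-3/2}\le C/\theta$ over the union of the intervals $J_\tau$. Also $(\lambda-\theta)L\le2$. We can therefore normalize $w$ so that $C^{-1}\le w_j(\tau)\le C$ for all $\tau$ and $j\in J_\tau$. Regularity gives $\|w\Psi\|=O_*((nh)^{1/2})$. By Proposition \ref{prop:resp}(1),
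\begin{equation}\label{eq:dr}
\Big(\int\|\sD^{1/2}w\mathsf r\|^2d\tau\Big)^{1/2}=O_*\big(\eta\,L^{1/2}n^2h^{1/2}\big).
\end{equation}
On the other hand,
\[
\Gamma_\tau(r^\eta)-\Gamma_\tau(r)=\sum_j\mathsf g_j(r_j^\eta-r_j),\qquad
\mathsf g=A_\tau r^\eta+A_\tau^\top r+bA_\tau r^\eta+A_\tau^\top F .
\]
We claim that $\|\sD^{-1/2}w^{-1}\mathsf g\|=O_*(n^{1/2})$. The last two terms of $\mathsf g$, and the contribution of the constant $\E r_j$ to the first two, have $\ell^2$ norm $O_*(\beta n^{1/2})$. They satisfy the claim because $\|\sD^{-1/2}\|=\theta^{-1/2}$. For the centered parts of the first two terms we use \eqref{eq:static}, together with
\[
\|\sD^{-1/2}\mathbf 1_{J_\tau}\|_{\rm HS}^2=\frac{|J_\tau|}{2\pi}\int_{-\pi}^\pi\frac{dk}{\theta+|k|}\le Cn\log n .
\]
This proves the claim. With \eqref{eq:dr} and the Cauchy-Schwarz inequality, we obtain $I^\eta-I^0=O_*(\eta B)$. Then \eqref{eq:FDT} gives $\E[(I^\eta)^2]=O_*(B)$. Since $\eta^2B\le1$, we also have $\E[(I^0)^2]=O_*(B)$, which proves \eqref{eq:goal}.
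\end{proof}

\section{Emergence of the Viscosity and the Noise}\label{sec:noise}
\subsection{Pulses in the Harmonic Chain}
We need a quantitative form of the O'Doherty-Anstey approximation. Put
\[
d(z)=\frac{\sigma^2z^2}8+\frac{z^3}{24}.
\]
For imaginary $z$, the first term gives the low-frequency Lyapunov exponent found in \cite{MI}.

\begin{lemma}\label{lem:wkb}
Almost surely, for all large $n$, the following holds for the masses $(m_j)$ and also for the reflected masses $(m_{-j})$. If $\Re z=1/\ell$ and $|\Im z|\le n^{\epsilon-1}\Lambda$, the equation $\Delta\psi_j=z^2m_j\psi_j$ has a solution, continuous in $z$, such that for $|j|\le n^3$
\[
\psi_j=e^{-zx_j+d(z)j}\big(1+O_*(n^{-1})\big),\qquad z^{-1}\nabla^+\psi_j=-\psi_j\big(1+O_*(n^{-1})\big).
\]
\end{lemma}
\begin{proof}
Let $\kappa=z-z^3/24+O(|z|^5)$ solve $2\sinh(\kappa/2)=z$. Put $\omega=e^{-2\kappa}$ and $g=z^2\sigma e^{-\kappa}$. Then $(1-|\omega|)^{-1}=O_*(n)$ and $g=O_*(n^{-5/2})$. With $\psi_0=1$ and $\psi_j/\psi_{j+1}=e^\kappa(1+R_j)$, the equation becomes
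\begin{equation}\label{eq:ric}
R_{j-1}=g\mu_j+\frac{\omega R_j}{1+R_j}.
\end{equation}
We solve it downward from $R_{2n^3}=0$. Its linearization has the solution $R_j^0=g\sum_{i=j+1}^{2n^3}\omega^{i-j-1}\mu_i$.

Let $I\subset[-n^3,n^3]$ be an interval. The linear map $\mu\mapsto(R^0_j)_{j\in I}$ has operator norm $O_*(|g|n)$ and Hilbert-Schmidt norm $O_*(|g|n^2)$. By \eqref{eq:static}, applied to $\mu$,
\[
R_j^0=O_*(n^{-2}),\qquad\sum_{j\in I}(R_j^0)^2=\frac{g^2|I|}{1-\omega^2}+O_*(n^{-2}).
\]
As for \eqref{eq:disorder}, these bounds hold almost surely for large $n$, simultaneously for all $|j|\le2n^3$, all $I$ and all $z$. The rest of the proof is deterministic.

The difference $R-R^0$ satisfies the linear recursion with source $-\omega R_j^2/(1+R_j)$. By downward induction, $R_j-R_j^0=O_*(n^{-3})$. Hence both bounds above hold for $R$ as well. Summing \eqref{eq:ric} over $I=(i_1,i_2]$ gives
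\[
(1-\omega)\sum_IR_j=g\sum_I\mu_j-\omega\sum_IR_j^2+O_*(n^{-2}).
\]
Since $\frac\omega{1-\omega}+\frac12=\frac{1+\omega}{2(1-\omega)}$, we obtain
\[
\log\frac{\psi_{i_1}}{\psi_{i_2}}=\kappa|I|+\frac g{1-\omega}\sum_I\mu_j-\frac12\Big(\frac g{1-\omega}\Big)^2|I|+O_*(n^{-1}).
\]
Now $g/(1-\omega)=z^2\sigma/(2\sinh\kappa)=\frac12z\sigma(1+O(|z|^2))$. So the right-hand side equals $z(x_{i_2}-x_{i_1})-d(z)|I|+O_*(n^{-1})$, which is the first claim. The second follows from $\psi_{j+1}/\psi_j=e^{-\kappa}/(1+R_j)$ and $1/|z|=O_*(n)$.
\end{proof}

\begin{lemma}\label{lem:pulse}
Let $f,g$ be admissible, and let $\tau,\tau'\in[0,TS]$ satisfy $a:=|\tau-\tau'|/S\le\delta$. Then
\begin{equation}\label{eq:pulse}
U_{\tau-\tau'}\phi_{\tau'}[f]=\phi_\tau[f+a\D_\pm f]+\zeta_\tau[f]+e,\qquad|e|=O_*(n^{-1}).
\end{equation}
If $\tau\le\tau'$, the sign is $+$ and $\zeta_\tau[f]$ is supported in $j>\tau+\ell$. If $\tau\ge\tau'$, the sign is $-$ and $\zeta_\tau[f]$ is supported in $j<\tau-\ell$. Moreover,
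\begin{equation}\label{eq:zeta}
\langle\zeta_\tau[f],\zeta_\tau[g]\rangle=\frac a4(f',g')+O_*(n^{-1}).
\end{equation}
\end{lemma}
\begin{proof}
The map $(r_j,v_j)(\tau)\mapsto(r_{-j-1},v_{-j})(-\tau)$ sends solutions to solutions for the reflected masses, and exchanges the two cases. It moves the argument of $f$ by $O(1/n)$, which only affects $e$. So we assume $\tau\ge\tau'$.

Cut $f$ off to $[-n^{2\epsilon},n^{2\epsilon}]$. For $k\in\R$, put $z=1/\ell+ik/n$ and $\check f(k)=\int f(y)e^{nzy}dy$. Then $f(y)=\frac1{2\pi}\int e^{-nzy}\check f(k)dk$, and the region $|k|>n^\epsilon\Lambda$ is negligible. The function
\[
\Phi_j(\tau)=-\frac1{2\pi\sqrt{2n}}\int_{|k|\le n^\epsilon\Lambda}e^{z\tau-d(z)\tau'}\big(z^{-1}\nabla^+\psi_j,\;\psi_j\big)\,\check f(k)\,dk
\]
solves $\dot\Phi=\sA\Phi$ exactly for $|j|<n^3$. Consider the strip $-3\ell\le j-\tau\le2n^\epsilon\ell$. There $d(z)(j-\tau)=O_*(n^{-2})$, and $d(z)(\tau-\tau')=O_*(\delta)$. By Lemma \ref{lem:wkb},
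\[
e^{z\tau-d(z)\tau'}\psi_j=e^{-nzy_j(\tau)}\big(1+aS\,d(z)+O_*(n^{-1})\big).
\]
Note that $\D_-e^{-nzy}=S\,d(z)e^{-nzy}$. Using also \eqref{eq:xj}, we get in the strip
\begin{equation}\label{eq:Phi}
\Phi_j(\tau)=\phi_\tau[f+a\D_-f]_j+O_*\big(n^{-3/2}e^{-(j-\tau)/\ell}\big).
\end{equation}

Multiply $\Phi$ by a smooth cutoff in $j-\tau$ that is supported in the strip and equals one on $[-2\ell,n^\epsilon\ell]$. Call the result $\Phi^c$. By \eqref{eq:Phi}, $|\Phi^c(\tau)-\phi_\tau[f+a\D_-f]|=O_*(n^{-1})$. The source $\dot\Phi^c-\sA\Phi^c$ has two parts. The front part is negligible by \eqref{eq:Phi}. The rear part is polynomially bounded and supported in $j\le\tau-2\ell+1$. By Proposition \ref{prop:resp}(2) with $b=0$ and \eqref{eq:cone}, its contribution to Duhamel's formula is negligible on $j\ge\tau-\ell$. This proves \eqref{eq:pulse}.

Finally, take the inner product of \eqref{eq:pulse} for $f$ with \eqref{eq:pulse} for $g$. The flow $U$ is orthogonal, and $\phi_\tau[\,\cdot\,]$ is negligible on the support of $\zeta_\tau$. By \eqref{eq:riemann},
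\[
(f,g)=(f+a\D_\pm f,\;g+a\D_\pm g)+\langle\zeta_\tau[f],\zeta_\tau[g]\rangle+O_*(n^{-1}).
\]
Since $(\D_\pm f,g)+(f,\D_\pm g)=-\frac14(f',g')$ and $a^2\le n^{-1}$, we obtain \eqref{eq:zeta}.
\end{proof}

\subsection{Proof of the Approximate Martingale Property}
\begin{proof}[Proof of Proposition \ref{prop:mart}]
We treat $\M^+$, and put $\tau'=St$. For $\M^-$ one takes $\tau'=Ss$ and uses the other case of Lemma \ref{lem:pulse}.

We first adjust the test vector so that $\sA$ acts on it as a derivative. Choose $j_0$ with $|x_{j_0}-\tau'|\le1$. Define $\mathsf m_j$ by $\mathsf m_{j_0}=0$ and $\mathsf m_j-\mathsf m_{j-1}=m_j$, and set
\[
\tilde\phi_j=(2n)^{-1/2}\Big(f\Big(\frac{\mathsf m_j}n\Big),\,-f\Big(\frac{j-j_0}n\Big)\Big).
\]
By \eqref{eq:disorder}, the coordinates $\mathsf m_j$, $j-j_0$ and $x_j-\tau'$ differ by $O_*(1)$ for $|j-j_0|\le\ell$. Taylor's theorem therefore gives
\[
\big|\tilde\phi-\phi_{\tau'}[f]\big|+\big|n\sA\tilde\phi+\phi_{\tau'}[f']\big|=O_*(n^{-1}).
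\]
Integrate \eqref{eq:pairing} with $\phi=U_{\tau-\tau'}\tilde\phi$ over $[Ss,St]$. By \eqref{eq:static2} and $\delta S\beta/n=n^{-1/4}$,
\[
\X_t(f)=\big\langle\xi(Ss),U_{Ss-\tau'}\phi_{\tau'}[f]\big\rangle+\frac1n\int_{Ss}^{St}\big\langle\bar F(\tau),U_{\tau-\tau'}\phi_{\tau'}[f']\big\rangle d\tau+O_*(n^{-1}).
\]
Insert \eqref{eq:pulse} in both terms. In the integral, the correction $a\D_+f'$ and the error $e$ contribute $O_*(n^{-1/4}\delta)=O_*(n^{-1})$. Hence
\begin{equation}\label{eq:step}
\X_t(f)-\X_s(f)=(t-s)\X_s(\D_+f)+\B_{s,t}(f)+Y_f+Z_f+O_*(n^{-1}),
\end{equation}
where
\[
Y_f=\langle\xi(Ss),\zeta_{Ss}[f]\rangle,\qquad Z_f=\frac1n\int_{Ss}^{St}\langle\bar F(\tau),\zeta_\tau[f']\rangle\,d\tau .
\]
By \eqref{eq:static2} and \eqref{eq:zeta}, we have $\|Y_f\|_p\le C\delta^{1/2}(f',f')^{1/2}+O_*(n^{-1/2})$ and $Z_f=O_*(n^{-1/4}\delta^{1/2})=O_*(n^{-5/8})$. In particular, \eqref{eq:step} yields \eqref{eq:Xinc} for every admissible function. Applying this to $\D_+f$, we may replace $(t-s)\X_s(\D_+f)$ by $\int_s^t\X_{t'}(\D_+f)dt'$, with error $O_*(n^{-1})$. Thus
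\[
\M^+_{s,t}(f)=Y_f+Z_f+O_*(n^{-1}),\qquad\M^+_{s,t}(f)\M^+_{s,t}(g)=Y_fY_g+O_*(n^{-1}).
\]
The first identity proves \eqref{eq:Msize}.

The vector $\zeta_\tau$ is supported in $j>\tau+\ell$, and the law of $\xi(\tau)$ is a product measure. Hence $Y_f$ and $Y_fY_g-\E[Y_fY_g]$ are centered and independent of $\mathcal G^<_s$. Likewise, $\langle\bar F(\tau),\zeta_\tau[f']\rangle$ is centered and independent of $\mathcal G^<_{\tau/S}$. If $G$ belongs to the past of $s$, its correlation with each of these variables is therefore negligible. By \eqref{eq:static2} and \eqref{eq:zeta},
\[
\E[Y_fY_g]=\frac{t-s}4(f',g')+O_*(n^{-1}).
\]
H\"older's inequality, applied to the error terms, now gives \eqref{eq:Morth}.
\end{proof}

\end{document}
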